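\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ap}{{\mathrm{ap}}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{Euler--Poisson Flow in Stars and Plasmas: Smooth implosion for every adiabatic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth radial solutions of the 3-d Euler--Poisson system can reach infinite density in finite time for every adiabatic exponent $\gamma\geq1$, whether the force is attractive or repulsive. The solutions are compactly supported perturbations, of arbitrarily small energy, of any given smooth radial equilibrium. The singularity is confined to one point of space-time. In particular, implosion occurs for polytropic stars with $\gamma>\frac43$, for white dwarfs below the Chandrasekhar mass, and for the two-fluid Euler--Maxwell system.

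The known examples of collapsing barotropic stars are driven by gravity and require $\gamma\leq\frac43$, and implosion is often said to be impossible beyond this value. The singularities found here are caused instead by the focusing of a pressure wave. They are modeled on smooth similarity solutions of the Euler system. Such solutions are known for $\gamma>1$, and we construct one for isothermal flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Equations}

The Euler--Poisson system for $J\geq1$ barotropic gases in $\RR^3_x$ reads
\begin{align}
\partial_t\rho_j+\dv(\rho_ju_j)&=0,\label{mass}\\
\partial_t(\rho_ju_j)+\dv(\rho_ju_j\otimes u_j)+\nabla p_j(\rho_j)&=\rho_jF_j,\qquad j=1,\dots,J,\label{mom}
\end{align}
where $\rho_j$, $u_j$ and $p_j$ are the density, velocity and pressure of the $j$th gas. All functions and fields below are \emph{radial}, i.e., equivariant under orthogonal maps, and $r=|x|$. Poisson's equation can then be integrated, and the forces take the form
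\begin{equation}\label{force}
F_j=g_j(x)+\sum_{l=1}^JK_{jl}M[\rho_l],\qquad M[\rho](x):=x\int_0^1\rho(\theta x)\theta^2\,d\theta.
\end{equation}
Here $M[\rho]$ is the only smooth radial field with divergence $\rho$. The $g_j$ are given smooth radial fields, and the $K_{jl}$ are arbitrary real constants. There are three main examples.
\begin{itemize}
\item A gaseous star: $J=1$, $K_{11}<0$, $g_1=0$.
\item Electrons in a fixed ion background $\rho_{\rm b}$: $J=1$, $K_{11}>0$, $g_1=-K_{11}M[\rho_{\rm b}]$.
\item A two-fluid plasma with charge-to-mass ratios $q_1,q_2$: $J=2$, $K_{jl}=4\pi q_jq_l$, $g_j=0$. Each radial solution also solves the two-fluid Euler--Maxwell system, with electric field $4\pi\sum q_lM[\rho_l]$ and no magnetic field.
\end{itemize}

We assume that the $p_j$ are smooth on $(0,\infty)$ with $c_j^2:=p_j'>0$. The first gas is the one that will implode, and we require that
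\begin{equation}\label{eos}
p_1'(\rho)=\rho^{\gamma-1}\Pi(\rho^{-\delta})\quad\text{for $\rho\geq1$},\qquad \gamma\geq1,\quad\delta>0,\quad \Pi\in C^\infty([0,1]),\quad \Pi(0)>0.
\end{equation}
A change in the unit of length gives $\Pi(0)=1$, which we assume from now on. Polytropic and isothermal gases satisfy \eqref{eos}. So does the white dwarf law $p'=C\rho^{2/3}(1+D\rho^{2/3})^{-1/2}$, with $\gamma=\frac43$ and $\delta=\frac23$.

Collapse will occur at $t=0$, and we set $\tau:=-t$. In terms of the fields $m_j:=M[\rho_j]$, conservation of mass says that
\begin{equation}\label{rho_u}
\rho_j=\dv m_j,\qquad \rho_ju_j=\partial_\tau m_j.
\end{equation}
Thus \eqref{mass}--\eqref{force} is equivalent to the following local system for $m=(m_1,\dots,m_J)$:
\begin{equation}\label{N}
\cN_j[m]:=\partial_\tau^2m_j-\dv\Big(\frac{\partial_\tau m_j\otimes\partial_\tau m_j}{\rho_j}\Big)-\nabla p_j(\rho_j)+\rho_j\Big(g_j+\sum_lK_{jl}m_l\Big)=0.
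\end{equation}
Earlier work is discussed in Section \ref{discussion}, after we have described the flows that govern the singularity.

\section{Similarity flows and the sonic condition}

Let $Z:=\{(\tau,x):\tau\geq0\}\setminus\{(0,0)\}$. Given $\lambda\in(0,1]$, a function on $Z$ is \emph{homogeneous of degree $\mu$} if $f(\ell\tau,\ell^\lambda x)=\ell^\mu f(\tau,x)$ for all $\ell>0$. The similarity variable is $y=r/\tau^\lambda$.

\begin{definition}\label{adm}
An \emph{admissible similarity flow} is a radial solution $(\rho_*,u_*)$ of the force-free Euler system with $p=\rho^\gamma/\gamma$ that has the following two properties.
\begin{itemize}
\item[(S1)] $\rho_*>0$ and $u_*$ are smooth on $Z$ and homogeneous of degrees $-a$ and $\lambda-1$, where
\begin{equation}\label{exponents}
a(\gamma-1)=2(1-\lambda),\qquad 0<b:=\frac a\lambda<\frac2\gamma.
\end{equation}
\item[(S2)] Let $U(y)$ and $S(y)$ be the radial speed and the sound speed $c_*$ at $\tau=1$. Then $\lambda y+U+S>0$ for $y\geq0$, while $\lambda y+U-S$ has exactly one zero $y_{\rm s}>0$, and this zero is simple.
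\end{itemize}
\end{definition}

For $\gamma>1$ such flows are provided by Buckmaster, Cao-Labora and G\'omez-Serrano \cite[Theorem 1.1]{bcg}, whose proof is partly computer-assisted. We use their result in the form recorded in \cite[Section 1.3]{cgss}. Let $\alpha=\frac{\gamma-1}2$. For each $\gamma>1$ there are a number $\lambda$ with $1<\frac1\lambda<2-\frac1\gamma$ and smooth radial profiles $\bar U,\bar S$ on $\RR^3$ such that
\[u_*=\lambda\tau^{\lambda-1}\bar U(x/\tau^\lambda),\qquad c_*=\rho_*^\alpha=\alpha\lambda\tau^{\lambda-1}\bar S(x/\tau^\lambda)\]
solve the Euler system. Moreover, for all $i\geq0$,
\[|\nabla^i\bar U|+|\nabla^i\bar S|\lesssim(1+y)^{1-\frac1\lambda-i},\qquad \bar S\gtrsim(1+y)^{1-\frac1\lambda},\qquad 1+\partial_y\bar U-\alpha|\partial_y\bar S|>0.\]

These flows are admissible. The first bound shows that all spatial derivatives of $u_*$ and $c_*$ remain locally bounded in $x\neq0$ as $\tau\downarrow0$. The equations then give the same for time derivatives, so $u_*$ and $c_*$ are smooth on $Z$. The second bound gives $c_*>0$ on $Z$, and the range of $\lambda$ gives \eqref{exponents}. The third shows that both functions $\lambda y+U\pm S$ have positive derivative. Since they equal $\pm S(0)$ at $y=0$ and tend to infinity, (S2) follows. The case $\gamma=1$ is treated in Section \ref{isothermal}.

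With an admissible flow we associate
\begin{equation}\label{mstar}
s:=\rho_*^{-1/a},\qquad m_*:=\frac{\rho_*(\tau u_*+\lambda x)}{3\lambda-a}.
\end{equation}
Both are smooth on $Z$, and they are homogeneous of degrees $1$ and $\lambda-a$. In particular, $s$ is comparable to $\tau+r^{1/\lambda}$. Conservation of mass and homogeneity give $\dv m_*=\rho_*$, so that $m_*=M[\rho_*]$ for $\tau>0$.

\section{Imploding Euler--Poisson flows}\label{discussion}

Fix an \emph{equilibrium}, i.e., a time-independent radial solution $(\bar\rho_j,0)$ of \eqref{mass}--\eqref{force} whose densities are smooth and positive in some ball $\{r<R_0\}$. Set $\bar m_j:=M[\bar\rho_j]$. We impose nothing outside this ball, so the equilibrium may be a star surrounded by vacuum. We look for flows on a time interval $[-T,0)$ with the following properties:
\begin{itemize}
\item[(A)] in $\{r<R_0\}$ the flow is smooth and has positive densities, up to and including $t=0$, except at the point $(t,x)=(0,0)$;
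\item[(B)] the flow coincides with the equilibrium outside a small ball, has the same masses, and is close to it in energy;
\item[(C)] $\rho_1(t,0)\to\infty$ as $t\uparrow0$.
\end{itemize}
Blowup of the density, as in (C), is what is meant by \emph{implosion}. Condition (A) guarantees that no shock forms first.

The theory of stellar collapse is organized around the exponent $\gamma=\frac43$; see the survey \cite{had}. At this value there are the homologous collapses of Goldreich and Weber \cite{gw}. Below it, Guo, Had\v zi\'c and Jang constructed dust-like collapses \cite{ghj1} and the isothermal Larson--Penston solution \cite{ghj2}. With Schrecker they obtained the Yahil solutions for $1<\gamma<\frac43$ \cite{ghjs1}. More recently, Chen and Lin \cite{cl} constructed collapsing white dwarfs above the Chandrasekhar mass. For the non-isentropic system, Alexander, Had\v zi\'c and Schrecker \cite{ahs} found supersonic similarity collapses with $\frac{19}{12}<\gamma<\frac{11}6$. These are not barotropic. In all these examples gravity acts at leading order.

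For barotropic stars with $\gamma>\frac43$, and for white dwarfs below the Chandrasekhar mass, the total energy controls the internal energy. This prevents mass from concentrating at a point \cite{dlyy}, and it underlies the stability theorems of Rein \cite{rein} and Luo--Smoller \cite{ls}. The conclusion is often stated more broadly: the introduction of \cite{ghjs2}, for instance, describes smooth implosion as impossible for $\gamma>\frac43$. However, an energy bound does not decide whether the density stays finite.

The corresponding question for plasmas also appears to be unanswered. Small irrotational disturbances of a constant state remain smooth for all time, as shown by Guo \cite{guo} for electrons and by Guo, Ionescu and Pausader \cite{gip} for two fluids. Large radial electron flows can break down \cite{gt}, but that argument does not identify the singularity.

\emph{Our aim is to show that flows satisfying (A)--(C) exist near every equilibrium, for every $\gamma\geq1$, and for either sign of the force.} As far as we know, they are the first imploding smooth barotropic stars with $\gamma>\frac43$, the first imploding white dwarfs of subcritical mass, and the first smooth implosions for these plasma models with pressure.

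The proof builds on several earlier works. Smooth Euler implosions were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{mrrs1,mrrs2}. The isothermal similarity ODEs, and unbounded solutions that pass through their sonic node with limited regularity, were analyzed by Jenssen and Tsikkou \cite{jt}. To obtain a smooth isothermal flow we shoot between two consecutive resonances at the node, as in \cite{mrrs1}. The choice of the resonances $3$ and $4$, and the use of a Taylor polynomial as a barrier, follow \cite{bcg}. In the isothermal case all inequalities can be checked by hand.

We avoid a stability analysis by building an approximate solution of infinite order and then solving backward from the singular time. This strategy appears in \cite{kst}. Shao, Wei and Zhang \cite{swz} applied it to imploding profiles for the defocusing wave equation, and we adopt their device of resolving resonances through meromorphic dependence on the degree. Here the expansion is carried out on all of $Z$, rather than in a cone. This yields (A) and allows the singularity to be inserted into a given equilibrium.

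Section \ref{isothermal} contains the isothermal similarity flow. The approximate solution is built in Section \ref{approx} and corrected to an exact one in Section \ref{exact}, which ends with the main result, Theorem \ref{main}. Section \ref{remarks} comments on its scope.

\section{Construction of a smooth isothermal similarity flow}\label{isothermal}

Let $\gamma=\lambda=1$, $\rho_*=\tau^{-a}\Omega(y)$ and $V:=y+U$. The Euler system becomes (cf.\ \cite{jt})
\begin{equation}\label{ode}
(V^2-1)U'=a+\frac{2U}y,\qquad \frac{\Omega'}\Omega=-VU'.
\end{equation}
The notation introduced in this section is used only here. We parametrize $a$ by $\nu\in[3,4]$ through
\[n=\sqrt\nu,\qquad k=\frac1n,\qquad Q=n-1+k,\qquad a=2-\frac2Q\in(0,\tfrac23].\]
With $y=Q(1+z)$ and $V=1+v(z)$, the first equation in \eqref{ode} is
\begin{equation}\label{vode}
v'=f(z,v):=Q+\frac{2(v-z)}{(1+z)v(2+v)}.
\end{equation}
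The center of motion is at $z=-1$, and the sonic point is $(z,v)=(0,0)$. We shall use the Briot--Bouquet theorem \cite{hille}: if $\Phi$ is analytic, $\Phi(0,w_0)=0$, and $\partial_w\Phi(0,w_0)$ is not a positive integer, then $zw'=\Phi(z,w)$ has a unique analytic solution with $w(0)=w_0$. This solution depends analytically on parameters.

\subsection{Barriers}
For a function $P(z)$ define
\[R[P]:=P(2+P)(P'-Q)-\frac{2(P-z)}{1+z},\qquad\text{so that}\qquad P'-f(z,P)=\frac{R[P]}{P(2+P)}.\]
Let $P_1=kz$, $P_2=P_1-Az^2$ and, for $\nu>3$, $P_3=P_2+Bz^3$, where
\[A=\frac{k(1-k)(2+k)}{2(1-2k^2)},\qquad G=4A^2-2Ak(1+k)+2(1-k),\qquad B=\frac G{2k(\nu-3)}.\]

\begin{claim}\label{barriers}
The following hold.
\begin{itemize}
\item[(i)] $R[P_1]=(1-n)kz^2\big(k+\frac2{1+z}\big)<0$ for $z>-1$, $z\neq0$.
\item[(ii)] $R[P_2]=Gz^3+O(z^4)$, and $G>\frac45$.
\item[(iii)] If $3<\nu\leq4$, then $R[P_3]=O(z^4)$. Also, $P_3>0$ and $R[P_3]\leq-z^4/10$ for $0<z\leq A/B$.
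\end{itemize}
\end{claim}

\begin{proof}
The formulas in (i) and (ii) follow by expanding, using $k-Q=1-n$. Note that $\frac12\leq k\leq\frac1{\sqrt3}<0.58$. The inequality $A\geq\frac54k$ is equivalent to $(4k+1)(2k-1)\geq0$, and $A<1$ is equivalent to $2k+3k^2-k^3<2$. Both hold in this range. Since $k(3-2k)\geq1$ and $2k(\nu-3)\leq1$, we get
\begin{equation}\label{Bbound}
B\geq G\geq Ak(3-2k)+2(1-k)\geq A+2(1-k)>A+\tfrac45.
\end{equation}
In particular, $A^2/B<\frac59$. Expanding once more gives
\[\frac{R[P_3]}{z^4}=3B(k^2-2A)+2(B-kA)(3Bz-2A)+\big(2kB+(A-Bz)^2\big)(P_3'-Q)+\frac{2(B+A+k-1)}{1+z}.\]
For $0<z\leq A/B$ we have $3Bz-2A\leq A$, and hence $P_3'-Q\leq1-n+A^2/B<0$. Therefore
\[\frac{R[P_3]}{z^4}\leq-B(4A-3k^2-2k)+2A-2(1-k).\]
Now $4A-3k^2-2k\geq3k(1-k)>0.7$. By \eqref{Bbound} the right-hand side is thus less than $1.3A-3.4(1-k)<-0.1$. Finally, $P_3/z\geq k-A^2/(4B)>0$.
\end{proof}

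\subsection{The solution inside the sonic point}
Put $V=(1+z)g(\zeta)$ with $\zeta=(1+z)^2$. Then
\[2\zeta g'=Q-g-\frac{2(g-1)}{1-\zeta g^2}.\]
The Briot--Bouquet theorem gives an analytic solution with $g(0)=\frac{Q+2}3>1$. The corresponding $U$ is odd and analytic in $y$. From now on $v$ denotes this solution of \eqref{vode}.

Near $z=-1$ we have $z<v<kz$. Along the line $v=z$ we have $f=Q>1$. Along $v=kz$, for $-1<z<0$, Claim \ref{barriers}(i) gives $f<k$. Hence $v$ exists and satisfies $z<v<kz$ on all of $(-1,0)$, and it depends continuously on $\nu$ there.

The quotient $\omega:=v/z\in(k,1)$ solves
\begin{equation}\label{omega}
z\omega'=Q-\omega+\frac{2(\omega-1)}{\omega(1+z)(2+\omega z)}=\frac{n-\omega}\omega(\omega-k)+O(z).
\end{equation}
Since $\frac{n-\omega}\omega>\frac12$, integration from $z=-\frac12$ gives $\omega-k=O(|z|^{1/2})$. It follows that $\frac{n-\omega}\omega\to\nu-1\geq2$, and a second integration gives $\omega-k=O(z)$. Thus
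\begin{equation}\label{quad}
v=kz+O(z^2)\qquad\text{as $z\uparrow0$, uniformly in $\nu\in[3,4]$.}
\end{equation}

\subsection{Selection of the exponent}
Whenever $w=kz+O(z^2)$ we have $\partial_vf(z,w)=\frac\nu z+O(1)$. By \eqref{quad}, the differences $d_i:=v-P_i$, $i=2,3$, therefore satisfy
\[d_i'=\Big(\frac\nu z+e_i(z)\Big)d_i+f(z,P_i)-P_i'\]
on an interval $[-z_0,0)$, with $e_i$ bounded. By Claim \ref{barriers},
\[f(z,P_2)-P_2'=-(\nu-3)Bz^2+O(z^3),\qquad f(z,P_3)-P_3'=Hz^3+O(z^4),\qquad H\geq\tfrac1{20}.\]
The choice of $z_0$ and all bounds are uniform for $\nu\in[3,4]$ when $i=2$, and for $\nu$ in compact subsets of $(3,4]$ when $i=3$.

Let $E_i(z):=|z|^\nu\exp\int_0^ze_i$. Then $(d_3/E_3)'=Hz^3|z|^{-\nu}+O(|z|^{4-\nu})$. Consequently
\[\kappa(\nu):=\lim_{z\uparrow0}\frac{v-P_3}{|z|^\nu}\]
exists for $3<\nu<4$, and it is continuous in $\nu$ by dominated convergence. The same formula shows that
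\[\kappa(\nu)=-\frac{Hz_0^{4-\nu}}{4-\nu}+O(1)\to-\infty\qquad\text{as $\nu\uparrow4$.}\]
Next, the function $d_2/E_2-Bz^3|z|^{-\nu}$ also tends to $\kappa(\nu)$ as $z\uparrow0$. Its derivative is $O(|z|^{3-\nu})$, uniformly for $\nu$ near $3$. Hence
\[\kappa(\nu)=Bz_0^{3-\nu}+O(1)\to+\infty\qquad\text{as $\nu\downarrow3$.}\]
We may therefore fix $\nu\in(3,4)$ with $\kappa(\nu)=0$.

As $\nu-1$ is not an integer, \eqref{omega} has an analytic solution with $\omega(0)=k$. This gives an analytic solution $v_{\rm an}$ of \eqref{vode} near $z=0$. The equation for $v_{\rm an}-P_3$ shows that
\begin{equation}\label{van}
v_{\rm an}=P_3+\frac H{4-\nu}z^4+O(z^5).
\end{equation}
The difference $d=v-v_{\rm an}$ solves $d'=(\frac\nu z+O(1))d$, and $d=o(|z|^\nu)$ because $\kappa(\nu)=0$. Thus $d\equiv0$, and $v$ continues analytically through the sonic point.

\subsection{The solution outside the sonic point}
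By \eqref{van}, $v>P_3$ for small $z>0$. Claim \ref{barriers}(iii) says that $P_3$ is a positive strict subsolution on $(0,A/B]$, so the inequality persists there. At $z=A/B$ we have $P_3=P_1$, and $P_1$ is a strict subsolution for $z>0$. Hence $v>kz$ for $z\geq A/B$. Since $f$ is bounded above along the solution for $z$ away from $0$, $v$ exists for all $z>0$.

In particular, $V\gtrsim y$ for large $y$. Then \eqref{ode} gives $U'=O(y^{-2})$, so $U$ has a finite limit. In the variable $\eta=1/y=\tau/r$ we obtain
\[\frac{dU}{d\eta}=-\frac{a+2\eta U}{(1+\eta U)^2-\eta^2},\qquad
\frac{d}{d\eta}\log(y^a\Omega)=\frac1\eta\Big(\frac{(1+\eta U)(a+2\eta U)}{(1+\eta U)^2-\eta^2}-a\Big).\]
Both right-hand sides are analytic at $\eta=0$. Thus $U$ and $r^a\rho_*=y^a\Omega$ are analytic in $\eta$ near $0$, and the latter is positive. At the center, $\Omega$ is even and analytic because $VU'$ is odd.

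\medskip
\noindent\textbf{Conclusion.} The flow just constructed satisfies (S1) with $\lambda=1$ and $0<a<\frac23$. It satisfies (S2) because $V\geq0$ and $V-1$ vanishes only at $y=Q$, where $v'=k\neq0$. An admissible similarity flow therefore exists for every $\gamma\geq1$, and we fix one for the rest of the paper.

\section{Construction of approximate Euler--Poisson flows}\label{approx}

\subsection{Expansions at the point of collapse}
Let $\cP^\mu$ consist of the finite sums $\sum_if_i(\log s)^i$, where the $f_i$ are radial, smooth on $Z$, and homogeneous of degree $\mu$. They may be scalar or tensor valued.

Let $\cA^\mu$ consist of the smooth radial functions, defined for small $s$, that have an asymptotic expansion $f\sim\sum_if_i$ with $f_i\in\cP^{\mu_i}$ and $\mu\leq\mu_0<\mu_1<\cdots\to\infty$. This means that, for each $N$, every sufficiently long partial sum differs from $f$ by a function whose derivatives of order at most $N$ are $O(s^N)$. The following rules are immediate from homogeneity and Taylor's formula.
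\begin{itemize}
\item $\cA^\mu\cA^{\mu'}\subset\cA^{\mu+\mu'}$, $\partial_\tau\cA^\mu\subset\cA^{\mu-1}$ and $\nabla\cA^\mu\subset\cA^{\mu-\lambda}$. Elements of $\cA^\mu$ are $O(s^{\mu'})$ for all $\mu'<\mu$.
\item If $f_1,\dots,f_i\in\cA^\mu$ are scalar, $\mu>0$, and $h$ is smooth, then $h(f_1,\dots,f_i)-h(0)\in\cA^\mu$.
\item Smooth radial vector fields on $\RR^3$ belong to $\cA^\lambda$, and $\bar\rho_j-\bar\rho_j(0)\in\cA^{2\lambda}$.
\end{itemize}
We call $f$ \emph{flat} if it lies in every $\cA^\mu$. Equivalently, $f$ extends smoothly to $(0,0)$ and all its derivatives vanish there. Any formal series of the above type is the expansion of some function. As in Borel's lemma, one multiplies the $i$th term by a cutoff in $s/s_i$, with $s_i\downarrow0$ rapidly.

\subsection{The linearized equations}
Linearizing the force-free polytropic version of \eqref{N} at $m_*$ gives
\[L_1w:=\partial_\tau^2w-\dv\big(\partial_\tau w\otimes u_*+u_*\otimes\partial_\tau w-(\dv w)\,u_*\otimes u_*\big)-\nabla(c_*^2\dv w).\]
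For $j\geq2$ we set
\[L_j:=\partial_\tau^2\quad\text{if $\lambda<1$},\qquad L_j:=\partial_\tau^2-p_j'(\bar\rho_j(0))\,\nabla\dv\quad\text{if $\lambda=1$}.\]
To invert these operators we need a fact about Fuchsian ODEs.

\begin{claim}\label{fuchs}
Let $I\ni0$ be a compact interval. Let the matrix $\mathsf A(z,\mu)$ and the vector $h(z,\mu)$ be entire in $\mu$ with values in $C^\infty(I)$. Assume that $\det(i-\mathsf A(0,\mu))\not\equiv0$ for each integer $i\geq1$, and that $Y_0(\mu)$ is meromorphic with $\mathsf A(0,\mu)Y_0+h(0,\mu)=0$. Then
\[zY'=\mathsf AY+h,\qquad Y(0)=Y_0,\]
has a solution that is meromorphic in $\mu\in\mathbb C$ with values in $C^\infty(I)$.
\end{claim}

\begin{proof}
Restrict $\mu$ to a disc and take an integer $N>2\sup|\mathsf A|$. The Taylor coefficients $Y_1,\dots,Y_{N-1}$ are found recursively by inverting $i-\mathsf A(0,\mu)$, so they are meromorphic. Writing $Y=\sum_{i<N}Y_iz^i+z^NX$ leads to
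\[X(z)=\int_0^1\theta^{N-1}(\mathsf AX+h_N)(\theta z)\,d\theta,\]
with $h_N$ smooth in $z$ and meromorphic in $\mu$. The right-hand side is a contraction in $C^0(I)$. It is also a contraction in each $C^l(I)$ for the norm $\sum_{i\leq l}\vartheta^i\sup|X^{(i)}|$, if $\vartheta$ is small. This gives the solution on the disc. It is the only smooth solution for all but finitely many $\mu$ in the disc, so the solutions on different discs agree.
\end{proof}

\begin{claim}\label{onto}
For each $j$ and each real $\mu_0$, the operator $L_j$ maps the vector fields in $\cP^{\mu_0}$ onto those in $\cP^{\mu_0-2}$.
\end{claim}

\begin{proof}
Let $f$ be a smooth radial field on $Z$ that is homogeneous of degree $0$. It suffices to find radial fields $w_\mu$, smooth on $Z$, homogeneous of degree $\mu$ and meromorphic in $\mu$, such that
\begin{equation}\label{family}
L_jw_\mu=s^{\mu-2}f.
\end{equation}
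Indeed, the residue of $i!\,(\mu-\mu_0)^{-i-1}w_\mu$ at $\mu_0$ then belongs to $\cP^{\mu_0}$, and $L_j$ maps it to $s^{\mu_0-2}(\log s)^if$. One may take its real part.

Consider $L_1$ first. With $w_\mu=\tau^\mu\Psi(y)\frac xr$, equation \eqref{family} becomes
\begin{equation}\label{linode}
\big[(\lambda y+U)^2-S^2\big]\Psi''+\big[\beta_1(y)-2\mu(\lambda y+U)\big]\Psi'+\beta_0(y,\mu)\Psi=h(y,\mu).
\end{equation}
The coefficients are smooth for $y>0$ and entire in $\mu$. By (S2), the only singular points are $0$ and $y_{\rm s}$.

At the center we write $\Psi=y\Phi(z)$ with $z=y^2$. The equation takes the form
\[z\Phi''+\big(\tfrac52+O(z)\big)\Phi'+O(1)\Phi=O(1),\]
with coefficients smooth in $z$. Claim \ref{fuchs} applies to $Y=(\Phi,\Phi')$, since $\mathsf A(0,\mu)$ has eigenvalues $0$ and $-\frac52$. At the sonic point we take $z=y-y_{\rm s}$ and $Y=(\Psi,\Psi')$. The leading coefficient has a simple zero, and $\lambda y+U=S>0$ there. So the eigenvalues are $0$ and a non-constant affine function of $\mu$, and Claim \ref{fuchs} applies again.

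At each of the two points we thus obtain a smooth particular solution. We also obtain a smooth solution of the homogeneous equation, normalized by $\Phi(0)=1$ or $\Psi(y_{\rm s})=1$. All four are meromorphic in $\mu$. They can be matched at $y_{\rm s}/2$, with meromorphic coefficients, provided that the Wronskian of the two homogeneous solutions does not vanish identically in $\mu$.

Suppose that the Wronskian vanishes at a real $\mu$ which is not a pole. Then $L_1w=0$ has a nontrivial smooth solution of degree $\mu$ in the closed cone $\{y\leq y_{\rm s}\}$. The quantities
\[\tilde\sigma=\frac{c_*\dv w}{\rho_*},\qquad\tilde u=\frac{\partial_\tau w-u_*\dv w}{\rho_*}\]
solve the linearized Euler system
\[(\partial_t+u_*\cdot\nabla)\tilde\sigma+c_*\dv\tilde u=O(\tau^{-1})(\tilde\sigma,\tilde u),\qquad(\partial_t+u_*\cdot\nabla)\tilde u+c_*\nabla\tilde\sigma=O(\tau^{-1})(\tilde\sigma,\tilde u),\]
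whose coefficients do not depend on $\mu$. The boundary of the cone moves with the characteristic speed $u_*\cdot\frac xr-c_*$, so no energy enters through it. Hence $e:=\int_{y\leq y_{\rm s}}(\tilde\sigma^2+|\tilde u|^2)\,dx$ satisfies $\frac{de}{dt}\leq Ce/\tau$. But $e$ is a constant multiple of $\tau^{2(\mu+a-1)+3\lambda}$. For sufficiently negative $\mu$ this forces $e=0$. Then $\dv w=0$, and so $w=0$, a contradiction.

We now have a meromorphic family of solutions of \eqref{linode} on $[0,\infty)$. To reach $\tau=0$, write $w_\mu=r^{\mu/\lambda}X(\eta)\frac xr$ with $\eta=\tau r^{-1/\lambda}$. By (S1), the ODE for $X$ has smooth coefficients up to $\eta=0$, where the coefficient of $X''$ equals $1$. So $X$ is smooth up to $\eta=0$ and meromorphic in $\mu$. This settles the case of $L_1$.

If $j\geq2$ and $\lambda=1$, then $L_j$ is the linearization at a constant state. The same proof applies, with $a=0$, $U=0$ and $S$ constant.

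If $j\geq2$ and $\lambda<1$, it is enough to invert $\partial_\tau$. With $\Psi=y\Phi(y^2)$ as above, the equation is $(\mu-\lambda)\Phi-2\lambda z\Phi'=h(z,\mu)$. Claim \ref{fuchs} applies at $z=0$, there are no other singular points, and $\eta=0$ is again a regular point.
\end{proof}

\subsection{A solution to infinite order at the point of collapse}
Set
\[m^0:=(m_*,\bar m_2,\dots,\bar m_J),\qquad d_1:=\lambda-a,\qquad d_j:=\lambda\quad(j\geq2),\]
so that $m_j^0\in\cA^{d_j}$. By \eqref{exponents} we have $0<a<2$. Fix $\delta_0>0$ with $\delta_0\leq\min\{2-a,a\delta,2\lambda\}$ and, if $\lambda<1$, also $\delta_0\leq2-2\lambda$.

\begin{claim}\label{gain}
We have $\cN_j[m^0]\in\cA^{d_j-2+\delta_0}$. Moreover, suppose that $m_l-m_l^0\in\cA^{d_l+\delta_0}$ and $w_l\in\cA^{d_l+\kappa}$ for all $l$, where $\kappa\geq\delta_0$. Then
\[\cN_j[m+w]-\cN_j[m]-L_jw_j\in\cA^{d_j-2+\kappa+\delta_0}.\]
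\end{claim}

\begin{proof}
We begin with the force. Since $\rho_j\in\cA^{d_j-\lambda}$ and $F_j\in\cA^{\lambda-a}$, we have
\[\rho_jF_j\in\cA^{d_j-2+(2-a)}.\]
Its increment under $m\mapsto m+w$ has degree higher by $\kappa$.

For $j=1$ we have $\rho_1/\rho_*-1\in\cA^{\delta_0}$, and therefore $\Pi(\rho_1^{-\delta})-1\in\cA^{a\delta}$. By \eqref{exponents}, $\rho_1^{\gamma-1}\nabla\rho_1\in\cA^{d_1-2}$. Replacing $\nabla p_1(\rho_1)$ by this expression thus causes an error in $\cA^{d_1-2+a\delta}$, whose increment again has degree higher by $\kappa$. What remains of $\cN_1$ is the force-free polytropic operator. It vanishes at $m_*$, and each of its terms has degree $d_1-2$ there. By Taylor's formula its increment is $L_1w_1$, plus terms containing $w_1$ and a further factor from $w_1$ or $m_1-m_*$. That factor raises the degree by at least $\delta_0$.

For $j\geq2$ we have $\rho_j-\bar\rho_j(0)\in\cA^{\delta_0}$ and $\partial_\tau m_j\in\cA^{\lambda-1+\delta_0}$. The convective term vanishes at $m^0$, and its increment lies in $\cA^{\lambda-2+\kappa+\delta_0}$. At $m^0$ the pressure term lies in $\cA^\lambda$. Its increment equals $p_j'(\bar\rho_j(0))\nabla\dv w_j$ modulo $\cA^{\kappa-\lambda+\delta_0}$. For $\lambda=1$ the displayed term is part of $L_j$. For $\lambda<1$ it belongs to $\cA^{\kappa-\lambda}\subset\cA^{\lambda-2+\kappa+\delta_0}$.
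\end{proof}

We now iterate. Suppose that $\cN_j[m^{i-1}]\in\cA^{d_j-2+i\delta_0}$ for all $j$. Only finitely many terms in its expansion have degree below $d_j-2+(i+1)\delta_0$. By Claim \ref{onto}, their sum equals $-L_jw^i_j$ for some $w_j^i\in\cA^{d_j+i\delta_0}$. By Claim \ref{gain}, $m^i:=m^{i-1}+w^i$ satisfies the same hypothesis with $i+1$ in place of $i$.

Let $m^\flat$ have the expansion $m^0+\sum_{i\geq1}w^i$. Applying Claim \ref{gain} to $m^\flat-m^i$, for every $i$, gives
\begin{equation}\label{flat}
m_j^\flat-m_j^0\in\cA^{d_j+\delta_0},\qquad\text{and}\qquad\cN_j[m^\flat]\text{ is flat.}
\end{equation}
Let $\rho_j^\flat$ and $u_j^\flat$ be given by \eqref{rho_u}. As $s\to0$,
\begin{equation}\label{sizes}
\begin{gathered}
\rho_1^\flat/\rho_*\to1,\qquad\rho_j^\flat\to\bar\rho_j(0)\quad(j\geq2),\\
|u_j^\flat|\lesssim s^{\lambda-1},\qquad|\nabla u_j^\flat|\lesssim s^{-1},\qquad|\nabla\log\rho_j^\flat|\lesssim s^{-\lambda}.
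\end{gathered}
\end{equation}
Since $s\gtrsim r^{1/\lambda}$, it follows that
\begin{equation}\label{integrable}
\rho_j^\flat\lesssim r^{-b},\qquad\rho_j^\flat|u_j^\flat|^2\lesssim r^{-b\gamma},\qquad|m_j^\flat(0,x)|\lesssim r^{1-b}.
\end{equation}

\subsection{Insertion into the equilibrium}
Fix $\eps\in(0,R_0)$ and a smooth radial function $\psi$ with integral $1$, supported in $\{\frac\eps4<r<\frac\eps2\}$. For small $r_0<\frac\eps4$, let $0\leq\chi\leq1$ be a radial cutoff that equals $1$ for $r\leq r_0/2$, vanishes for $r\geq r_0$, and has $|\nabla\chi|\lesssim1/r_0$. Define
\[h_j(x):=\nabla\chi\cdot\big(m_j^\flat(0,x)-\bar m_j\big),\qquad\theta_j:=\int h_j\,dx=O(r_0^{3-b}),\]
and
\[m_j^\sharp:=\bar m_j+\chi(m_j^\flat-\bar m_j)-M[h_j-\theta_j\psi].\]
The last term vanishes for $r\leq r_0/2$. It also vanishes for $r\geq\eps/2$, since $h_j-\theta_j\psi$ has integral zero. Thus $m^\sharp=m^\flat$ near the center, and $m^\sharp=\bar m$ for $r\geq\eps/2$. Furthermore,
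\begin{equation}\label{glued}
\dv m_j^\sharp=\chi\rho_j^\flat+(1-\chi)\bar\rho_j+\theta_j\psi+O(\tau),\qquad\partial_\tau m_j^\sharp=\chi\rho_j^\flat u_j^\flat.
\end{equation}
We choose $r_0$ small first, and then restrict to small $\tau$. The densities are then bounded below by a positive constant in $\{r\leq\eps\}$. By \eqref{integrable} and $b\gamma<2$ we can also arrange that
\begin{equation}\label{small}
\sum_j\int_{r<\eps}\Big(|\dv m_j^\sharp-\bar\rho_j|^{3\gamma/2}+\frac{|\partial_\tau m_j^\sharp|^2}{\dv m_j^\sharp}\Big)dx<\frac\eps2.
\end{equation}

The error $\cN[m^\sharp]$ is flat at $(0,0)$ and vanishes for $r\geq\eps/2$. It remains to remove its Taylor series along $\{\tau=0\}$. We define smooth radial fields $v_i(x)$, $i\geq2$, recursively. Each will be flat at $x=0$ and supported in $\{r\leq\eps/2\}$. Suppose that
\[e_i:=\cN\Big[m^\sharp+\sum_{2\leq l<i}\frac{\tau^l}{l!}v_l\Big]\]
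vanishes to order $i-2$ along $\{\tau=0\}$; for $i=2$ this is no condition. By Claim \ref{gain}, $e_i$ is flat at $(0,0)$. Hence $v_i:=-\partial_\tau^{i-2}e_i(0,\cdot)$ has the stated properties. The only second $\tau$-derivative in \eqref{N} is its first term, so $e_{i+1}$ vanishes to order $i-1$.

Borel's lemma in $\tau$ now gives a smooth radial $v$ with Taylor series $\sum\tau^iv_i/i!$. It is supported in $\{r\leq\eps/2\}$ and flat at $(0,0)$.

\medskip
\noindent\textbf{Conclusion.} The field $m^\ap:=m^\sharp+v$ defines, through \eqref{rho_u}, a flow $(\rho_j^\ap,u_j^\ap)$ that conserves mass exactly and equals the equilibrium for $r\geq\eps/2$. It satisfies \eqref{sizes} near $(0,0)$ and, for small $\tau$, \eqref{small}. Its error obeys
\begin{equation}\label{error}
\|\cN_j[m^\ap](\tau)\|_{H^k}\leq C_{k,N}\tau^N\qquad\text{for all $k$ and $N$.}
\end{equation}

\section{Approximate flows as asymptotics of exact solutions}\label{exact}

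Everything will take place in $\{r\leq\eps\}$. We may therefore modify the $\bar\rho_j$ outside a slightly larger ball so that they are smooth, positive, and constant at large distances. We adjust the $g_j$ there to retain an equilibrium.

\subsection{The equations for the correction}
Let $\sigma_j:=\int_1^{\rho_j}c_j(\rho)\frac{d\rho}\rho$. Equations \eqref{mass}--\eqref{mom} become
\[(\partial_t+u_j\cdot\nabla)\sigma_j+c_j\dv u_j=0,\qquad(\partial_t+u_j\cdot\nabla)u_j+c_j\nabla\sigma_j=F_j.\]
For $\cU=(\sigma_j,u_j)_j$, the left-hand sides have the form $\partial_t\cU+\sum_iA_i(\cU)\partial_i\cU$ with symmetric matrices $A_i$. Put $\cV:=\cU-\cU^\ap$ and $W_j:=m_j-m_j^\ap$. We must solve
\begin{align}
\partial_t\cV+\sum_iA_i(\cU)\partial_i\cV&=-\sum_i\big(A_i(\cU)-A_i(\cU^\ap)\big)\partial_i\cU^\ap+\Big(0,\ \sum_lK_{jl}W_l+\frac{\cN_j[m^\ap]}{\rho_j^\ap}\Big)_j,\label{Veq}\\
\partial_tW_j&=\rho_j^\ap u_j^\ap-\rho_ju_j.\label{Weq}
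\end{align}

The densities $\rho_j^\ap$ are bounded below, and those with $j\geq2$ are also bounded above. On such ranges, \eqref{eos} and $\partial_\sigma=(\rho/c)\partial_\rho$ show that all derivatives of positive order of the $A_i$ are bounded. For the same reason, $|\partial_\sigma^l\rho_j|\lesssim\rho_j/c_j$ for $l\geq1$. Fix $\vartheta\in(0,1)$ so small that $|\cV|\leq\vartheta$ implies $\frac12\leq\rho_j/\rho_j^\ap\leq2$.

Every derivative of $\cU^\ap$ is bounded by a power of $1/\tau$. In addition, \eqref{sizes} gives the two sharper bounds
\begin{equation}\label{critical}
|\nabla\cU^\ap|\leq\frac C\tau,\qquad\frac{r\rho_j^\ap}{c_j(\rho_j^\ap)}\leq\frac C\tau\quad\text{for $r\leq\eps$.}
\end{equation}
For $j=1$ the second quantity is $O(s^{1-a})$ near the origin, and we have used $a<2$.

The system \eqref{Veq}--\eqref{Weq} is local and symmetric hyperbolic. We solve it in the direction of increasing $\tau$, with zero data at $\tau=\tau_n$, where $\tau_n\downarrow0$. Standard theory \cite{majda} gives a smooth local solution, which is radial by uniqueness. For $r\geq\eps/2$ the zero function solves the system and the characteristic speeds are bounded. Hence $\cV$ and $W$ are supported in $\{r\leq\eps\}$ for $\tau\leq T$, where $T>0$ does not depend on $n$. Finally, \eqref{Weq} and conservation of mass give $\dv W_j=\rho_j-\rho_j^\ap$, so that $W_j=M[\rho_j-\rho_j^\ap]$.

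\subsection{Energy estimates}
Write $\|\cdot\|_k$ for the $H^k(\RR^3)$ norm, and set $\|\cdot\|_{-1}:=0$.

\begin{claim}\label{energy}
For each $k\geq0$ there are constants $C_k$ and $N_k$, independent of $n$, such that
\[\frac d{d\tau}\|\cV\|_k\leq\frac{C_k}\tau\|\cV\|_k+C_k\tau^{-N_k}\Big(\|\cV\|_{k-1}+\sum_j\|\cN_j[m^\ap]\|_k\Big)\]
as long as $\|\cV\|_{W^{1,\infty}}\leq\vartheta$.
\end{claim}

\begin{proof}
Minkowski's inequality applied to \eqref{force} gives $\|M[f]\|_0\leq2\|rf\|_0$. By \eqref{critical}, therefore, $\|W\|_0\leq C\tau^{-1}\|\cV\|_0$. For $k\geq1$ we use that $W_j$ is curl-free and supported in a fixed ball. Together with Moser's composition estimate this yields
\[\|W_j\|_k\leq C\|\rho_j-\rho_j^\ap\|_{k-1}\leq C\tau^{-N_k}\|\cV\|_{k-1}.\]

Now apply $\partial_x^\alpha$, $|\alpha|\leq k$, to \eqref{Veq} and integrate against $\partial_x^\alpha\cV$. It suffices to consider $|\alpha|=k$. By symmetry and \eqref{critical}, the principal term contributes at most $C\tau^{-1}\|\cV\|_k^2$.

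Some of the remaining local terms are $O(|\cV|)$ times products of derivatives of $\cU^\ap$. In $L^2$ these are bounded by $C\tau^{-1}\|\cV\|_0$ if $k=0$, and by $C\tau^{-N_k}\|\cV\|_0$ otherwise. Each other term is a bounded function times a product of at least two derivatives of $\cV$ and $\cU^\ap$, of total order $k+1$. There are three cases.
\begin{itemize}
\item If only $\cV$ occurs, the Gagliardo--Nirenberg inequality and $|\nabla\cV|\leq1$ give the bound $C\|\cV\|_k$.
\item If the product is $\nabla\cU^\ap\,\nabla^k\cV$, then \eqref{critical} gives the bound $C\tau^{-1}\|\cV\|_k$.
\item Otherwise there is a single factor from $\cV$, of order at most $k-1$, or there are several, of total order at most $k$. The Gagliardo--Nirenberg inequality then gives the bound $C\tau^{-N_k}\|\cV\|_{k-1}$.\qedhere
\end{itemize}
\end{proof}

The integrating factor in Claim \ref{energy} is a fixed power of $\tau$, whereas the error \eqref{error} vanishes to infinite order. Induction on $k$ therefore gives
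\begin{equation}\label{decay}
\|\cV(\tau)\|_k\leq C_{k,N}\tau^N\qquad\text{for all $k$ and $N$,}
\end{equation}
uniformly in $n$, as long as $\|\cV\|_{W^{1,\infty}}\leq\vartheta$. Take $k=3$ and $N=1$, and decrease $T$ so that \eqref{decay} implies $\|\cV\|_{W^{1,\infty}}\leq\vartheta/2$. By continuity, the solutions exist and obey \eqref{decay} on all of $[\tau_n,T]$.

The equations give corresponding bounds for time derivatives. By the Arzel\`a--Ascoli theorem, a subsequence converges to a smooth radial solution of \eqref{Veq}--\eqref{Weq} on $(0,T]\times\RR^3$. It is supported in $\{r\leq\eps\}$, and all its derivatives vanish to infinite order as $\tau\downarrow0$. Since $m_j=M[\rho_j]$, the resulting flow solves \eqref{mass}--\eqref{force}. We restore the original equilibrium for $r\geq\eps$ and decrease $T$ once more. With \eqref{sizes} and \eqref{small} we arrive at the main result.

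\begin{theorem}\label{main}
Consider the system \eqref{mass}--\eqref{force} with arbitrary constants $K_{jl}$, and with $p_1$ satisfying \eqref{eos} for some $\gamma\geq1$. Let $(\bar\rho_j,0)$ be a radial equilibrium whose densities are smooth and positive in $\{r<R_0\}$. There are exponents $\lambda\in(0,1]$ and $b\in(0,\frac2\gamma)$, depending only on $\gamma$, for which the following holds. For each $\eps\in(0,R_0)$ there are $T\in(0,\eps)$ and a radial solution on $[-T,0)$ such that:
\begin{itemize}
\item[(i)] The solution is $C^\infty$, with positive densities, on $\big([-T,0]\times\{r<R_0\}\big)\setminus\{(0,0)\}$.
\item[(ii)] For $r\geq\eps$, the solution and the fields $M[\rho_j]$ coincide with those of the equilibrium. For all $t\in[-T,0]$,
\[\sum_j\int\big(|\rho_j-\bar\rho_j|^{3\gamma/2}+\rho_j|u_j|^2\big)\,dx<\eps.\]
\item[(iii)] There are constants $C_1,C_2>0$ such that
\[\rho_1(t,0)\sim C_1|t|^{-b\lambda}\quad\text{as $t\uparrow0$},\qquad\rho_1(0,x)\sim C_2|x|^{-b}\quad\text{as $x\to0$.}\]
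The other densities stay bounded in $\{r\leq\eps\}$. If $\gamma=1$, so do all velocities.
\end{itemize}
In particular, every Lane--Emden star, including those with $\gamma>\frac43$, and every static white dwarf has smooth imploding perturbations of the same mass and arbitrarily small energy. The same holds for the constant neutral states of the electron Euler--Poisson system and of the two-fluid Euler--Maxwell system, where either species may be chosen to implode.
\end{theorem}

\section{Final remarks}\label{remarks}

Lane--Emden stars with $\gamma>\frac43$ exist for every mass, and static white dwarfs exist for every mass below the Chandrasekhar limit \cite{ly}. Theorem \ref{main} thus shows that no smallness condition on the mass keeps the density finite. This is consistent with the energy bounds recalled in Section \ref{discussion}. At collapse, the mass within radius $r$ is of order $r^{3-b}$ and the internal energy is finite, so no point mass forms.

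The Poisson force is smaller than the inertial terms by the factor $s^{2-a}$. This is why its sign plays no role. It also explains why the blowup rate $|t|^{-a}$ is slower than the free-fall rate $|t|^{-2}$ of the Larson--Penston and Yahil solutions. For $\gamma\leq\frac43$, the present flows are therefore of a different type from the gravitational collapses.

Finally, our perturbations are small in energy but not in amplitude, and we make no claim of stability. The smooth Euler implosions are unstable to earlier shock formation \cite{crs}, and we expect the same here. Nor do we treat equilibria without spherical symmetry, or the continuation of the flow past collapse.

\end{document}
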